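\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{algorithm}{\sc Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathrm{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eop}{\hfill$\Box$}

\begin{document}

\title[A roadmap algorithm by penalization]{A roadmap algorithm for general algebraic sets by penalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

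\begin{abstract}
Let $Z\subset\R^k$ be the zero set of a polynomial of degree at most $d\ge2$, with coefficients in an ordered subring $\D$ of a real closed field $\R$. Basu, Roy, Safey El Din and Schost proved that a roadmap of $Z$ can be computed deterministically with $d^{O(k\sqrt k)}$ operations in $\D$. We give a short proof of their theorem, which also lowers the bound to $(kd)^{O(k\log k)}$. Polar varieties are replaced by sublevel sets of penalized polynomials. The roadmap is then defined by an explicit formula and computed by standard quantifier elimination.
\end{abstract}

\maketitle

\section{Introduction}

Two basic algorithmic questions about a semi-algebraic set are how many connected components it has, and whether two given points lie in the same one. Schwartz and Sharir \cite{SS} answered both by cylindrical decomposition, at a cost doubly exponential in the number $k$ of variables. Canny \cite{Canny} obtained a singly exponential cost by reducing them to the same questions about a curve, called a roadmap. For an algebraic set defined in degree $d$, his method leads to a deterministic algorithm of complexity $d^{O(k^2)}$ \cite{BPR00}.

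Canny's recursion lowers the dimension by one at a time. Safey El Din and Schost \cite{SS11} proved a connectivity theorem that allows larger steps, and deduced a randomized algorithm with exponent $O(k\sqrt k)$ for smooth bounded hypersurfaces. Basu, Roy, Safey El Din and Schost \cite{BRSS} then reached $d^{O(k\sqrt k)}$ deterministically, for every real algebraic set.

Later algorithms halve the dimension at each step. That of Basu and Roy \cite{BR} is deterministic and general, and has complexity $(k^{\log k}d)^{O(k\log^2k)}$. It covers polar varieties by charts and introduces four infinitesimals at each level of the recursion. Those of Safey El Din and Schost \cite{SS17} and of Pr\'ebet, Safey El Din and Schost \cite{PSS1,PSS2} run within $(kd)^{O(k\log k)}$ operations, but they are randomized and need regularity assumptions. In all these works much of the effort goes into keeping the sets met in the recursion in good position, and into computing with them.

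The purpose of this paper is to prove the theorem of \cite{BRSS} by an argument that avoids both tasks. Throughout, $\R$ is a real closed field and $\D\subset\R$ is an ordered domain. The words \emph{connected}, \emph{component} and \emph{path} have their semi-algebraic meaning. Complexity counts arithmetic operations and sign tests in $\D$, as in \cite{BPR}.

\begin{definition}
A \emph{roadmap} of a semi-algebraic set $Z\subset\R^k$ is a semi-algebraic subset $\cR\subset Z$ of dimension at most one such that:
\begin{itemize}
\item[$\RM_1$.] the intersection of $\cR$ with each component of $Z$ is connected;
\item[$\RM_2$.] for each $c\in\R$, the set $\cR$ meets each component of $Z\cap\{X_1=c\}$.
\end{itemize}
If $\cR$ contains a finite set $\cM_0$, it is a roadmap of $(Z,\cM_0)$.
\end{definition}

We prove the following. The representations of the input and output are described in Section~\ref{sec:rep}.

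\begin{theorem}\label{thm:main}
Let $k,d\ge2$, and let $Z\subset\R^k$ be the zero set of a polynomial $Q\in\D[X_1,\dots,X_k]$ of degree at most $d$.
\begin{enumerate}
\item[a)] A deterministic algorithm computes a roadmap of $Z$ with complexity $(kd)^{O(k\log k)}$.
\item[b)] Given also a set $\cM_0\subset Z$ of $\delta\ge1$ points, by real univariate representations of degree $(kd)^{O(k\log k)}$, it computes a roadmap of $(Z,\cM_0)$ with complexity $\delta^{O(1)}(kd)^{O(k\log k)}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
With complexity $(kd)^{O(k\log k)}$ one can count the components of $Z$, and decide whether two points given as in b) lie in the same component.
\end{corollary}

\begin{remark}
Since $k\le d^{\log_2k}$, we have
\[
(kd)^{O(k\log k)}\le d^{O(k\log^2k)}\le d^{O(k\sqrt k)}.
\]
The case $k=1$ reduces to $k=2$ by taking $Q^2+X_2^2$. So these statements contain Theorem~1.2 and Corollary~1.3 of \cite{BRSS}. To our knowledge the bound $(kd)^{O(k\log k)}$ is new for general algebraic sets.
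\end{remark}

\section{Outline}

The recursive scheme of \cite{SS11,BRSS} replaces a set by the union of a $p$-dimensional polar variety and finitely many fibers of the projection to the first $p$ coordinates. We keep this scheme, in the balanced form of \cite{BR,SS17}. We also sweep by the levels of a proper polynomial, as is done in \cite{BR,PSS1}.

The difference is that we only consider sublevel sets $\{f\le\rho\}$ in affine spaces. The polar variety of such a set is cut out by the equations $\partial f/\partial X_j=0$, $j>p$. Instead of imposing these equations, we add a quadratic penalty to $f$, a device that goes back to Courant \cite{Courant}:
\[
g=f+\lambda\sum_{j>p}\Bigl(X_j\frac{\partial f}{\partial X_j}\Bigr)^2 .
\]
The set $\{g\le\rho\}$ lies between the polar variety and $\{f\le\rho\}$. It is again a sublevel set, so the step can be repeated unchanged. The connectivity result that justifies the step holds for every $\lambda>0$, and is proved in Section~\ref{sec:conn}.

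In Section~\ref{sec:def} we start from a large multiple of $Q^2$ plus a sum of high powers of the variables, a standard deformation \cite[Chapter 12]{BPR}. Thanks to the factors $X_j$ in the penalty, the leading terms remain pure powers throughout the recursion. Division by these terms shows that all critical sets are finite, and that the final sets tend to curves. The union of these limits over all $\rho$ is a roadmap of $Z$, whether or not $Z$ is bounded.

The recursion has depth $\lceil\log_2k\rceil$, so it unfolds into a formula with $O(k\log k)$ variables. The algorithm of Section~\ref{sec:main} writes down this formula and eliminates its quantifiers. It computes none of the intermediate points or sets, and calls no earlier roadmap algorithm. The two elimination results that it uses are stated in Section~\ref{sec:rep}. The conversion of the output into curve segments is left to Section~\ref{sec:app}.

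\section{Connectivity results}\label{sec:conn}

The results of this section hold over any real closed field.

\begin{notation}
We write $\pi_p$ for the projection to the first $p$ coordinates, and
\[
[M]_p=\pi_p^{-1}(\pi_p(M))
\]
for the union of its fibers through a set $M$. If $M\neq\emptyset$, then $[M]_0$ is the whole space. A semi-algebraic subset $T\subset S$ is a \emph{skeleton} of $S$ if its intersection with each component of $S$ is non-empty and connected. This relation, called good connectivity in \cite{BR}, is transitive.
\end{notation}

\begin{remark}\label{rem:min}
Let $f$ be a polynomial with $\{f\le t\}$ bounded, and let $C$ be a component of $\{f\le t\}\cap\pi_p^{-1}(y)$. A point minimizing $f$ on $C$ is a local minimum of $f$ on $\pi_p^{-1}(y)$. Hence $C$ contains a point where $\partial f/\partial X_j=0$ for all $j>p$.
\end{remark}

The next statement plays the role of \cite[Theorem 14]{SS11} and of the connectivity result in \cite[Section 3]{BRSS}.

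\begin{proposition}\label{prop:conn}
Let $f\le g$ be polynomials on $\R^n$ that are equal at every point where $\partial f/\partial X_j=0$ for all $j>p$. Let $N$ be a finite set containing the zeros of $\nabla f$ and the zeros of $\nabla g$. If $S=\{f\le\rho\}$ is bounded, then
\[
T=\{g\le\rho\}\cup(S\cap[N]_p)
\]
is a skeleton of $S$.
\end{proposition}

\begin{proof}
In a semi-algebraic family defined over $\mathbb Q$, lying in the same component of a member is expressed by one formula over all real closed fields. This follows from Hardt's triviality theorem over the real algebraic numbers \cite[Theorem 5.45 and Proposition 5.24]{BPR}. So the proposition is a first-order sentence once $n$, $p$, the degrees and $\#N$ are fixed, and by the transfer principle we may assume $\R=\mathbb R$.

For $t\le\rho$, call a component of a set $\{f\le t\}\cap\pi_p^{-1}(y)$ a \emph{$t$-slice}. By Remark~\ref{rem:min}, every $t$-slice meets $\{g\le t\}$. In particular $T$ meets every component of $S$. It remains to show that any partition $T=A\sqcup B$ into closed sets extends to a partition of $S$ into closed sets.

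Let $A_t$ be the union of the $t$-slices that meet $A\cap\{g\le t\}$, and define $B_t$ in the same way. These sets increase with $t$, and $A_t\cup B_t=\{f\le t\}$. The set $\{(x,t)\mid t\le\rho,\ x\in A_t\}$ is compact, because a bounded sequence of compact connected sets has a subsequence with a connected Hausdorff limit. The same holds for $B$. A slice meeting $[N]_p$ is a connected subset of $T$, so it lies in $A$ or in $B$. It follows that $A\subset A_\rho$ and $B\subset B_\rho$, and it suffices to prove $A_\rho\cap B_\rho=\emptyset$.

Suppose not. By compactness there is a least $t$ with $A_t\cap B_t\ne\emptyset$. Some $t$-slice $C$ then contains points $x_A\in A$ and $x_B\in B$ at which $g\le t$. As $C$ meets both $A$ and $B$, it misses $N$. Put
\[
A'=\bigcup_{s<t}A_s,\qquad B'=\bigcup_{s<t}B_s .
\]
By the choice of $t$, these sets partition $\{f<t\}$. They are open, since for $s<t$ they agree on $\{f<s\}$ with the disjoint closed sets $A_s$ and $B_s$.

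Since $\nabla g(x_A)\ne0$, there are points $x$ arbitrarily near $x_A$ with $g(x)<t$. They lie in $T$ and not in the closed set $B$, so $x\in A_{g(x)}\subset A'$. Thus $x_A\in\overline{A'}$, and likewise $x_B\in\overline{B'}$.

Since $\nabla f$ does not vanish on $C$, each point of $C$ has arbitrarily small neighborhoods whose intersection with $\{f<t\}$ is non-empty and connected. So each point of $C$ lies in exactly one of $\overline{A'}$ and $\overline{B'}$. This contradicts the connectedness of $C$.
\end{proof}

\begin{lemma}\label{lem:glue}
For $i=1,2$, let $T_i$ be a closed skeleton of a closed semi-algebraic set $S_i$. If $T_1\cap T_2$ meets every component of $S_1\cap S_2$, then $T_1\cup T_2$ is a skeleton of $S_1\cup S_2$.
\end{lemma}

\begin{proof}
The components of $S_1\cup S_2$ correspond to those of the bipartite graph that joins a component $C_1$ of $S_1$ to a component $C_2$ of $S_2$ when they meet. In that case $C_1\cap C_2$ contains a component of $S_1\cap S_2$, so $C_1\cap T_1$ meets $C_2\cap T_2$. Hence $T_1,T_2$ define the same graph.
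\end{proof}

\section{Representations of points and curve segments}\label{sec:rep}

\begin{definition}
The \emph{Thom encoding} of a root $\alpha\in\R$ of a non-zero $P\in\D[U]$ is the list of signs of the derivatives of $P$ at $\alpha$; it determines $\alpha$. A \emph{real univariate representation} consists of such data and of $P_0,\dots,P_k\in\D[U]$, with $P_0$ prime to $P$. It represents the point with coordinates $P_i(\alpha)/P_0(\alpha)$, $1\le i\le k$.

A \emph{curve segment} consists of an open interval $I$ whose finite endpoints are given by Thom encodings, polynomials $P,P_0,\dots,P_k\in\D[U,W]$, and a Thom encoding that selects a root $w(u)$ of $P(u,W)$ for every $u\in I$. It represents the image of the map
\[
\gamma(u)=\bigl(P_i(u,w(u))/P_0(u,w(u))\bigr)_{1\le i\le k},
\]
which must be defined, continuous and injective on $I$. The same data with $I$ a single point represent a point.
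\end{definition}

We use two standard results. A formula has \emph{size} at most $\kappa$ if its length and the degrees of its polynomials are at most $\kappa$. All coefficients are in $\D$.

\begin{itemize}
\item[(E1)] \cite[Theorem 14.16]{BPR} Consider a formula with one block of $n$ existential quantifiers, $O(1)$ free variables, and $O(1)$ atoms of degree at most $e\ge2$. An equivalent quantifier-free formula of size $e^{O(n)}$ can be computed with complexity $e^{O(n)}$.
\item[(E2)] \cite[Chapter 11]{BPR} Consider a formula of size $\kappa$ with $O(1)$ variables in all. With complexity and output size $\kappa^{O(1)}$ one can eliminate its quantifiers, and compute a cylindrical decomposition adapted to its polynomials, with their signs on each cell.
\end{itemize}

To keep the number of free variables bounded, we encode a curve in $\R^k$ by a subset of $\R^4$. For $x\in\R^k$ and $\Gamma\subset\R^k$ put
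\[
x[s]=x_1+x_2s+\dots+x_ks^{k-1},\qquad
E(\Gamma)=\{(s',x[s'],s,x[s])\mid x\in\Gamma,\ s',s\in\R\}.
\]
The following algorithm recovers $\Gamma$. It relies only on (E2), and is described in Section~\ref{sec:app}.

\begin{algorithm}\label{alg:param}{\bf [Parametrization of a Curve]}
\begin{itemize}
\item[]{\sc Input.} A quantifier-free formula of size $\kappa$ defining $E(\Gamma)$, where $\Gamma\subset\R^k$ is semi-algebraic of dimension at most one.
\item[]{\sc Output.} A partition of $\Gamma$ into points and curve segments, and the graph that joins each segment to the points in its closure. The components of this graph correspond to those of $\Gamma$.
\item[]{\sc Complexity.} $(k\kappa)^{O(1)}$.
\end{itemize}
\end{algorithm}

\section{A roadmap obtained by deformation}\label{sec:def}

\subsection{Deformation}

Let $\K=\R\langle\eps\rangle$ be the real closed field of algebraic Puiseux series in a positive infinitesimal $\eps$. We write $\alpha\preceq\beta$ if $|\alpha|\le c\beta$ for some $c\in\R$. On the elements $\alpha\preceq1$, said to be \emph{bounded over $\R$}, taking the constant term is a ring homomorphism $\lim$ to $\R$. Its kernel consists of the infinitesimals. We recall three facts \cite[Section 3.3 and Proposition 12.43]{BPR}.
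\begin{itemize}
\item[(P1)] A formula $\Psi(\lambda)$ with coefficients in $\R$ holds in $\K$ at $\lambda=1/\eps$ if and only if it holds in $\R$ for all large $\lambda$.
\item[(P2)] A point $x\in\K^k$ bounded over $\R$ is the value at $\eps$ of the extension to $\K$ of a path $\xi:[0,t_0]\to\R^k$, with $\xi(0)=\lim x$.
\item[(P3)] The image under $\lim$ of a connected semi-algebraic set bounded over $\R$ is semi-algebraic and connected.
\end{itemize}

\begin{notation}
Let $Q,Z,k,d$ be as in Theorem~\ref{thm:main}, and let $\cM\subset\R^k$ be finite and non-empty. Put
\[
m=\lceil\log_2k\rceil,\qquad \bar d=2^{m+2}d,\qquad \Delta=2^m\bar d\le16k^2d,
\]
\[
\lambda_0=1/\eps,\qquad \lambda_{\ell+1}=\lambda_\ell^{\Delta^{k+2}},\qquad
F=X_1^{\bar d}+\dots+X_k^{\bar d}+\lambda_0Q^2 .
\]
For $f\in\K[X_1,\dots,X_k]$ and $M\subset\K^k$ put
\[
\theta_jf=X_j\frac{\partial f}{\partial X_j},\qquad
\Cr_p(f,M)=\{x\in[M]_p\mid\theta_jf(x)=0\text{ for all }j>p\}.
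\]
\end{notation}

\begin{definition}\label{def:tree}
We define a binary tree whose nodes are tuples $\nu=(a,b,f,M)$. The root is $(0,k,F,\cM)$ and has depth $0$. A node with $b=a+1$ is a leaf. For any other node, of depth $\ell$, put
\begin{align*}
p&=\lfloor(a+b)/2\rfloor, & g&=f+\lambda_{\ell+1}\sum_{j>p}(\theta_jf)^2,\\
N&=M\cup\Cr_a(f,M)\cup\Cr_a(g,M), & M'&=N\cup\Cr_p(g,N).
\end{align*}
Its left child is $(a,p,g,M')$ and its right child is $(p,b,f,M')$.

For $\rho\in\R$ let
\[
S_\nu(\rho)=\{x\in[M]_a\mid f(x)\le\rho\},
\]
and let $T_\nu(\rho)$ be the union of these sets over the leaves of the subtree rooted at $\nu$. At the root we write $S(\rho)$ and $T(\rho)$. Finally,
\[
\cR=\bigcup_{\rho\in\R}\lim T(\rho).
\]
\end{definition}

The tree has $k$ leaves and depth at most $m$. At every node $f\ge F\ge\sum_jX_j^{\bar d}$, so $S_\nu(\rho)$ is bounded over $\R$. The rest of this section proves the following.

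\begin{proposition}\label{prop:roadmap}
The set $\cR$ is a roadmap of $(Z,\cM\cap Z)$.
\end{proposition}

\subsection{Finiteness and dimension}

\begin{lemma}\label{lem:shape}
At a node $(a,b,f,M)$ of depth $\ell$, the coefficients of $f$ are $\preceq\lambda_\ell^2$, and
\[
f=\sum_{j=1}^kc_jX_j^{d_j}+h,\qquad c_j\ge1,\quad d_j\in\{\bar d,2\bar d,4\bar d,\dots,2^\ell\bar d\},
\]
where every monomial $X^\alpha$ of $h$ satisfies
\begin{equation}\label{eq:weight}
2^{m-\ell}\sum_{j\le b}\frac{\alpha_j}{d_j}+\sum_{j>b}\frac{\alpha_j}{d_j}<1 .
\end{equation}
\end{lemma}

\begin{proof}
At the root, the left side of \eqref{eq:weight} is at most $2^m\cdot2d/\bar d=1/2$. The statement clearly passes to a right child.

Consider a left child. The coefficients of $g$ are $\preceq\lambda_{\ell+1}\lambda_\ell^4\le\lambda_{\ell+1}^2$. Let $\omega(\alpha)$ be the left side of \eqref{eq:weight} with $p$ in place of $b$; this change does not increase it. For $j>p$ we have $\theta_jf=d_jc_jX_j^{d_j}+\theta_jh$. The first term has $\omega=1$. The monomials of $\theta_jh$ occur in $h$, so they have $\omega<1$. Hence
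\[
g=\sum_{j\le p}c_jX_j^{d_j}+\sum_{j>p}\lambda_{\ell+1}d_j^2c_j^2X_j^{2d_j}+h',
\]
with $\omega<2$ on the monomials of $h'$. For the child, the left side of \eqref{eq:weight} is $\omega/2$.
\end{proof}

For such an $f$, give $X_j$ the \emph{weight} $\Delta/d_j$, an integer between $1$ and $2^m$. Then $X_j^{d_j}$ has weight $\Delta$, and the monomials of $h$ have smaller weight.

\begin{lemma}\label{lem:div}
Let $f$ be the polynomial of a node of depth $\ell$, and let $0\le p<k$. Every monomial $\mu$ of weight at most $n$ can be written as
\[
\mu=r_\mu+\sum_{j>p}q_j\,\theta_jf ,
\]
where the $q_j$ are polynomials with coefficients $\preceq\lambda_\ell^{2n}$, and the monomials of $r_\mu$ have weight at most $n$ and degree less than $\Delta$ in each of $X_{p+1},\dots,X_k$. Moreover, $\Cr_p(f,M)$ is finite for every finite $M$.
\end{lemma}

\begin{proof}
If no $X_j^{d_j}$ with $j>p$ divides $\mu$, take $r_\mu=\mu$. Otherwise
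\[
\mu=\mu'X_j^{d_j}=(d_jc_j)^{-1}(\mu'\theta_jf-\mu'\theta_jh).
\]
Here $\mu'\theta_jh$ is a combination of monomials of weight at most $n-1$, with coefficients $\preceq\lambda_\ell^2$. The first claim follows by induction on $n$. It shows that the polynomial functions on $\Cr_p(f,\{x\})$ form a finite-dimensional space, so this set is finite.
\end{proof}

Thus all the sets $M$ and $N$ in the tree are finite, and $S_\nu(\rho)$ and $T_\nu(\rho)$ are closed.

\begin{lemma}\label{lem:dim}
The set $\cR$ lies in an algebraic subset of $\R^k$ of dimension at most one.
\end{lemma}

\begin{proof}
Fix a leaf $(b-1,b,g,M)$ and a point $y\in\pi_{b-1}(M)$, and let
\[
Y=\{x\in\K^k\mid\pi_{b-1}(x)=y,\ g(x)\preceq1\}.
\]
The set $\cR$ is a finite union of such sets $\lim Y$. If $b=k$, then $\lim Y$ lies in a line. Let $b<k$. It suffices to find, for each pair $i\ne i'$, a non-zero polynomial in $\R[X_i,X_{i'}]$ that vanishes on $\lim Y$.

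Consider the last left turn on the way from the root to the leaf. It is made at a node of some depth $\ell$, whose polynomial $f\ge0$ satisfies $g=f+\lambda_{\ell+1}\sum_{j>b}(\theta_jf)^2$. Put $L=\Delta^k$ and $n=\Delta L$, so that $\lambda_{\ell+1}=\lambda_\ell^{\Delta n}$. Every $x\in Y$ is bounded over $\R$ and satisfies $\theta_jf(x)\preceq\lambda_\ell^{-\Delta n/2}$ for $j>b$.

The $(L+1)^2$ monomials $\mu=X_i^\alpha X_{i'}^\beta$ with $0\le\alpha,\beta\le L$ have weight at most $2^{m+1}L<n$. Apply Lemma~\ref{lem:div} to them, with this $f$ and with $p=b$. For $x\in Y$ we get
\[
\mu(x)-r_\mu(x)\preceq\lambda_\ell^{2n-\Delta n/2},
\]
which is infinitesimal since $\Delta>4$.

The polynomials $r_\mu(y,X_b,\dots,X_k)$ have degree less than $n$ in $X_b$ and less than $\Delta$ in each other variable. So they lie in a space of dimension at most $n\Delta^{k-1}=L^2$, and there is a relation
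\[
\sum_\mu e_\mu\, r_\mu(y,X_b,\dots,X_k)=0,\qquad e_\mu\in\K,\quad\max_\mu|e_\mu|=1 .
\]
Then $\sum_\mu e_\mu\mu(x)$ is infinitesimal for all $x\in Y$. Hence the non-zero polynomial $\sum_\mu(\lim e_\mu)\mu$ vanishes on $\lim Y$.
\end{proof}

\subsection{The roadmap properties}

\begin{lemma}\label{lem:tree}
For every node $\nu=(a,b,f,M)$, the set $T_\nu(\rho)$ is a skeleton of $S_\nu(\rho)$ and contains $M\cap S_\nu(\rho)$. Moreover, $T(\rho)$ meets every component of every set $S(\rho)\cap\{X_1=c\}$.
\end{lemma}

\begin{proof}
We omit $\rho$ and argue by induction from the leaves, where there is nothing to prove. Let $S_1,T_1$ and $S_2,T_2$ be the sets of the left and right child of $\nu$. Since $[M']_a=[M]_a$ and $[M']_p=[N]_p\subset[M]_a$, we have
\[
S_1=\{x\in[M]_a\mid g(x)\le\rho\},\qquad S_2=\{x\in[N]_p\mid f(x)\le\rho\}.
\]
The set $[M]_a$ is a finite disjoint union of affine spaces, and $N$ contains the critical points of the restrictions of $f$ and $g$ to each of them. Proposition~\ref{prop:conn}, applied in each of these spaces, shows that $S_1\cup S_2$ is a skeleton of $S_\nu$.

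By Remark~\ref{rem:min}, every component of $S_1\cap S_2=\{x\in[N]_p\mid g(x)\le\rho\}$ contains a point of $\Cr_p(g,N)\subset M'$. By induction this point lies in $T_1\cap T_2$. By Lemma~\ref{lem:glue}, $T_\nu=T_1\cup T_2$ is a skeleton of $S_1\cup S_2$, and hence of $S_\nu$. Also $M\cap S_\nu\subset M'\cap S_2\subset T_2$.

For the last claim, let $a=0$. By Remark~\ref{rem:min}, $S_1$ meets every component of every fiber of $\pi_p$ on $S_\nu$. So every component of $S_\nu\cap\{X_1=c\}$ contains a component of $S_1\cap\{X_1=c\}$. Now follow the leftmost branch from the root to its leaf.
\end{proof}

By construction there is a first-order formula $\Phi(\lambda,\rho,x)$, with coefficients in $\R$, such that $\Phi(1/\eps,\rho,x)$ defines $T(\rho)$ in $\K^k$ for each $\rho\in\R$.

\begin{lemma}\label{lem:formula}
Let $\Phi$ be any such formula, and let $\varphi:\R^k\to\R^q$ be linear. A point $v$ lies in $\varphi(\cR)$ if and only if the following holds in $\R$:
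\begin{equation}\label{eq:formula}
\exists\rho\ \ \forall\eta>0\ \ \exists\lambda'\ \ \forall\lambda>\lambda'\ \ \exists x\ \ \bigl(\Phi(\lambda,\rho,x)\wedge\|\varphi(x)-v\|^2<\eta\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By (P1), the formula says that for some $\rho\in\R$, the function $\|\varphi(x)-v\|^2$ takes values on $T(\rho)$ below each positive $\eta\in\R$. As $T(\rho)$ is closed and bounded, the function attains its minimum there. So the condition means that $\varphi(x)-v$ is infinitesimal for some $x\in T(\rho)$, that is, $\varphi(\lim x)=v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:roadmap}]
The set $\cR$ is semi-algebraic by Lemma~\ref{lem:formula}, with $\varphi$ the identity. It has dimension at most one by Lemma~\ref{lem:dim}. On $S(\rho)$ we have $Q^2\le\eps\rho$, so $\lim S(\rho)\subset Z$ and $\cR\subset Z$. Conversely, each point of $Z$, and the extension to $\K$ of each path in $Z$, lies in $S(\rho)$ for large $\rho\in\R$. In particular $\cM\cap Z\subset\cR$ by Lemma~\ref{lem:tree}.

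\smallskip\noindent{\bf Proof of $\RM_1$.}
We first show that each $x\in S(\rho)$ is joined to $\lim x$ by a path in $S(\rho)$. Write $x=\xi(\eps)$ as in (P2). By (P1), after decreasing $t_0$,
\[
\sum_j\xi_j(t)^{\bar d}+Q(\xi(t))^2/t\le\rho\qquad\text{for }0<t\le t_0,
\]
and this remains true over $\K$. For $0<t\le\eps$ it gives $F(\xi(t))\le\rho$. So the restriction of $\xi$ to $[0,\eps]$ is the required path.

Now let $z,z'\in\cR$ be joined by a path in $Z$. The sets $S(\rho)$ and $T(\rho)$ increase with $\rho$. Choose $\rho$ so large that $S(\rho)$ contains the extension of this path, and that $z=\lim x$ and $z'=\lim x'$ with $x,x'\in T(\rho)$. Then $x$ and $x'$ lie in one component of $S(\rho)$. By Lemma~\ref{lem:tree} they lie in one component of $T(\rho)$. By (P3) its limit is a connected subset of $\cR$ containing $z$ and $z'$.

\smallskip\noindent{\bf Proof of $\RM_2$.}
Let $C$ be a component of $Z\cap\{X_1=c\}$. Choose $z\in C$ and $\rho$ with $z\in S(\rho)$, and let $C'$ be the component of $z$ in $S(\rho)\cap\{X_1=c\}$. By (P3), $\lim C'\subset C$. By Lemma~\ref{lem:tree}, $C'$ meets $T(\rho)$. So $C$ meets $\cR$.
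\end{proof}

\section{Main result}\label{sec:main}

It remains to choose the formula $\Phi$ with few variables and low degree.

\begin{algorithm}\label{alg:main}{\bf [Roadmap by Penalization]}
\begin{itemize}
\item[]{\sc Input.} $Q$, and $\delta\ge0$ real univariate representations describing $\cM_0\subset Z$, as in Theorem~\ref{thm:main}.
\item[]{\sc Output.} A roadmap of $(Z,\cM_0)$, given by points, curve segments and their adjacency graph.
\item[]{\sc Complexity.} $(\delta+1)^{O(1)}(kd)^{O(k\log k)}$.
\item[]{\sc Procedure.}
\item[]Step 1. Let $\cM$ consist of the origin and of the points $x$ that satisfy
\begin{equation}\label{eq:start}
\exists t\quad P(t)=0,\qquad P_0(t)x_i=P_i(t)\quad(1\le i\le k)
\end{equation}
for one of the input representations. The Thom encodings are ignored. Let $T(\rho)$ and $\cR$ be given by Definition~\ref{def:tree}. Write down the formula $\Phi$ described below.
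\item[]Step 2. Form \eqref{eq:formula} with $\varphi(x)=(x[s'],x[s])$ and $v=(u,w)$. Eliminate $x$ and the bound variables of $\Phi$ by (E1), separately for each disjunct of $\Phi$. Then eliminate $\rho,\eta,\lambda',\lambda$ by (E2).
\item[]Step 3. Apply Algorithm~\ref{alg:param} to the resulting formula in $(s',u,s,w)$.
\end{itemize}
\end{algorithm}

We now describe $\Phi$. Call a \emph{move} the passage from a point $x$ to a point $x'\in\Cr_q(f,\{x\})$, for given $q$ and $f$. It is expressed by the equations
\[
x'_j=x_j\quad(j\le q),\qquad\theta_jf(x')=0\quad(j>q).
\]
In Definition~\ref{def:tree}, $M'$ is the set of points reached from $M$ by one of $3\cdot2=6$ sequences of at most two moves. Choose a leaf $(a,a+1,f,M)$, one of the six sequences at each of its ancestors, and one of the $\delta+1$ descriptions in Step~1. To this choice attach the formula which says that there are points $x^0,\dots,x^n$ such that
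\begin{itemize}
\item $x^0$ satisfies the chosen description;
\item consecutive points are related by the $n\le2m$ chosen moves;
\item $\pi_a(x)=\pi_a(x^n)$ and $f(x)\le\rho$.
\end{itemize}
Let $\Phi$ be the disjunction of these formulas. There are at most $(\delta+1)k6^m$ of them.

We remove the large exponents by adding existential variables. Introduce $y_0=\lambda$ and $y_{i+1}=y_i^\Delta$ for $i<(k+2)m$, and write $y_{(k+2)\ell}$ in place of $\lambda_\ell$. In \eqref{eq:start}, introduce $t_0=t$ and $t_{i+1}=t_i^\Delta$, and write each $t^e$ as $\prod_it_i^{e_i}$, where the $e_i$ are the $O(k\log k)$ digits of $e$ in base $\Delta$. Finally, replace the equations of each disjunct by the sum of their squares.

\medskip\noindent{\sc Proof of correctness.}
The set $\cM$ contains $\cM_0$. It is finite because $P$ and $P_0$ are coprime, and \eqref{eq:start} has the same solutions over $\K$ as over $\R$. So $\Phi(1/\eps,\rho,x)$ defines $T(\rho)$. By Lemma~\ref{lem:formula}, Step~2 produces a formula for $E(\cR)$. By Proposition~\ref{prop:roadmap}, $\cR$ is a roadmap of $(Z,\cM_0)$. \eop

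\medskip\noindent{\sc Complexity analysis.}
Regard the polynomials of the tree as polynomials in the $X_j$ and the $y_i$. A left turn takes degree $e$ to degree at most $2e+1$, so all of them have degree less than $2^m(\bar d+1)\le2\Delta$. Each call to (E1) therefore involves
\begin{itemize}
\item three atoms, of degree $\Delta^{O(1)}$;
\item $O(k\log k)$ existential variables;
\item the seven free variables $\lambda,\rho,\eta,s',u,s,w$.
\end{itemize}
Expanding these atoms and running (E1) costs $\Delta^{O(k\log k)}$. The disjunction of the results has size $(\delta+1)\Delta^{O(k\log k)}$. The call to (E2) involves eight variables, so its cost is polynomial in this size. The same is then true of Step~3. As $\Delta\le16k^2d$, the bound follows. \eop

\begin{proof}[Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Algorithm~\ref{alg:main} proves the theorem, with $\delta=0$ for part a). By $\RM_1$ and $\RM_2$, the components of $Z$ correspond to those of the output graph. To locate a given point $x$ in this graph, recall from Section~\ref{sec:app} that every piece $\gamma(I)$ is parametrized by a linear form $u$. So it suffices to test, for each piece and each $i$, whether $u(x)\in I$ and $\gamma_i(u(x))=x_i$. These are sentences in $O(1)$ variables, and (E2) applies.
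\end{proof}

\section{Appendix: computing the curve segments}\label{sec:app}

We describe Algorithm~\ref{alg:param}. It recovers the coordinates of a point by differentiating with respect to the coefficients of a linear form. This is a classical device of Kronecker, also used in \cite{Renegar}.

\medskip\noindent{\sc Procedure.}

\smallskip\noindent Step 1.
Call $s'$ \emph{bad} if, for some $u$ and $s$, the set $\{w\mid(s',u,s,w)\in E(\Gamma)\}$ contains an open interval. Compute the set of bad values by (E2), and fix the least natural number $s'$ that is not bad. Substituting it gives a formula for
\[
E'=\{(u,s,w)\mid u=x[s']\text{ and }w=x[s]\text{ for some }x\in\Gamma\}.
\]

\smallskip\noindent Step 2.
Let $\mathcal H$ consist of the polynomials of this formula and all their derivatives with respect to $w$. Compute a cylindrical decomposition adapted to $\mathcal H$, for the order $u,s,w$. Call a cell of the $(u,s)$-plane a \emph{band} if its non-empty fibers over the $u$-axis are open intervals. Over each $u$, at most $n=\kappa^{O(1)}$ values of $s$ lie in no band. By intersecting the bands with the lines $s=0,\dots,n$, partition the $u$-axis into points and open intervals $I$, each with an integer $s_0$ such that $I\times\{s_0\}$ lies in one band $J$.

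\smallskip\noindent Step 3.
For each $I$, and each cell contained in $E'$ above the corresponding band $J$, choose $H\in\mathcal H$ with $H=0$ and $H_w\ne0$ on the cell. Here subscripts denote partial derivatives. Let $\partial$ be the derivation $\partial_s-(H_s/H_w)\partial_w$. By induction, $H_w^{2j}\,\partial^jw$ is a polynomial of degree $O(j\kappa+1)$. Put $P=H(u,s_0,w)$ and $P_0=k!\,H_w(u,s_0,w)^{2k}$, and define $P_1,\dots,P_k\in\D[u,w]$ by
\begin{equation}\label{eq:taylor}
\sum_{j=0}^{k-1}\frac{(\partial^jw)(u,s_0,w)}{j!}\,(X-s_0)^j=\sum_{i=1}^k\frac{P_i}{P_0}\,X^{i-1}.
\end{equation}
Output $I,P,P_0,\dots,P_k$, with the Thom encoding given by the signs of $\mathcal H$ on the cell.

\smallskip\noindent Step 4.
For each segment $\gamma$, and each output point $z$ over an endpoint $\alpha$ of its interval, test by (E2) whether $\gamma_i(u)\to z_i$ as $u\to\alpha$, for $i=1,\dots,k$. If so, join $\gamma$ to $z$.

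\medskip\noindent{\sc Proof of correctness.}
The values $x[1],\dots,x[k]$ determine $x$. Hence $s'$ is bad exactly when $x\mapsto x[s']$ has an infinite fiber on $\Gamma$. Write $\Gamma$ as a finite union of points and Nash arcs. A form with an infinite fiber is constant on one of the arcs. For two distinct points $x,x'$ of an arc, $x[s']=x'[s']$ holds for at most $k-1$ values of $s'$. So the bad values are finite in number. For the chosen $s'$, each set $\Gamma_u=\{x\in\Gamma\mid x[s']=u\}$ is finite.

The fiber of $E'$ over $u$ is the union of the graphs of the polynomials $s\mapsto x[s]$, $x\in\Gamma_u$. So the cells of $E'$ above $J$ are disjoint graphs of continuous functions $w=\sigma(u,s)$. Fix $u\in I$. Over the interval $J_u$ the graph of each $s\mapsto x[s]$ is connected, so it is the graph of one function $\sigma(u,\cdot)$. Every $\sigma(u,\cdot)$ arises in this way, from exactly one $x\in\Gamma_u$.

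At a point of such a cell, some member of $\mathcal H$ vanishes without vanishing on the whole vertical line. Otherwise all signs would be locally constant on that line, and $E'$ would contain a vertical interval. A suitable derivative $H$ of this member has a simple root at the point. Signs are constant on the cell, so the choice in Step~3 is possible.

Implicit differentiation gives $\partial_s^j\sigma=(\partial^jw)(u,s,\sigma)$. At $w=\sigma(u,s_0)$, the left side of \eqref{eq:taylor} is therefore the Taylor expansion of $x[X]$ at $s_0$, and $P_i/P_0=x_i$. So the output maps $\gamma$ are continuous and satisfy $\gamma(u)[s']=u$, and their images partition $\Gamma$.

One piece can meet the closure of another only if the first is a point and the second is a segment converging to it at an end of its interval. Step~4 finds these pairs. As the pieces are connected, the graph has the stated property. \eop

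\medskip\noindent{\sc Complexity analysis.}
The bad set is finite and is defined by a formula of size $\kappa^{O(1)}$, so $s'\le\kappa^{O(1)}$. Each step consists of $(k\kappa)^{O(1)}$ polynomial operations and calls to (E2), on data of size $(k\kappa)^{O(1)}$ in $O(1)$ variables. \eop

\begin{remark}
Our segments are parametrized by the linear form $x[s']$, while those of \cite{BRSS} are parametrized by coordinates. The latter form can be obtained within the same bound. Cut each segment into pieces on which some coordinate is strictly monotone, and apply Steps~2 and~3 to each piece with that coordinate as $u$. These steps only use the finiteness of the fibers of $u$. The set $E'$ of a piece, and the new adjacencies, are computed from the parametrizations by (E2).
\end{remark}

\end{document}
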